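\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
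\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Flow reversal past a body of revolution]{Flow reversal for the steady Navier--Stokes equations past a sphere and other bodies of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady axisymmetric Navier--Stokes flow in the exterior of a smooth body of revolution in $\R^3$, with the no-slip condition on the body and a uniform stream at infinity.
We prove that, once the Reynolds number exceeds a constant depending only on the body, every solution contains a standing vortex ring: the flow reverses its direction, stagnates on a circle, and has a family of closed streamlines.
The result applies to the sphere and to every spheroid, however slender.
No boundary-layer expansion, inviscid limit or bound uniform in the viscosity is assumed.
The proof combines maximum principles, an identity for the pressure drop along the wall, and a geometric estimate that limits the influence of the wake on the flow upstream of it.
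\end{abstract}
\maketitle

\section{Introduction}

A slow viscous stream follows the surface of a sphere from the front pole to the rear pole. A faster one does not: at a Reynolds number of about $20$ a ring of recirculating fluid appears behind the sphere \cite{Taneda,JP}, and the steady axisymmetric solutions computed in \cite{Fornberg} retain such a ring up to Reynolds number $5000$. Prandtl \cite{Prandtl} explained phenomena of this kind by observing that fluid retarded by friction cannot climb the pressure rise behind a body. The aim of this paper is to deduce the existence of the ring from the Navier--Stokes equations.

Let $\cB\subset\R^3$ be a compact body with $C^\infty$ boundary, diffeomorphic to a ball and invariant under rotations about the $z$-axis. We normalize it so that it lies in the closed unit ball and contains the origin in its interior. In $\cE:=\R^3\setminus\cB$ we consider
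\begin{equation}\label{NS}
\left\{
\begin{aligned}
&u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \nabla\cdot u=0 &&\text{in }\cE,\\
&u=0&&\text{on }\partial\cB,\\
&u\to\mathbf e_z&&\text{as }|x|\to\infty .
\end{aligned}
\right.
\end{equation}
The Reynolds number is proportional to $\nu^{-1}$. By an \emph{axisymmetric solution} we mean a smooth solution $u=u_z(z,r)\mathbf e_z+u_r(z,r)\mathbf e_r$ with $\nabla u\in L^2(\cE)$, where $r$ is the distance from the axis. At least one exists for every $\nu>0$ (see \cite{Leray,KPR}). Our results are the following.
\begin{enumerate}
\item If $\nu$ is small, the stream function of every axisymmetric solution changes sign.
\item Consequently the axial velocity is negative somewhere, the velocity vanishes on a circle inside the fluid, and closed streamlines fill a set of positive volume.
\end{enumerate}

\medskip
\noindent{\bf Separation in the Prandtl equations.}
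For the steady Prandtl equations, an adverse pressure gradient can end the forward-moving solution at a finite distance; see \cite{OS}. The resulting singularity was analyzed by Dalibard and Masmoudi \cite{DM}, by Shen, Wang and Zhang \cite{SWZ}, and by Duong, Ghoul, Iyer and Maekawa \cite{DGIM}. Reversed flow is studied in \cite{IM,DMR}. These results do not transfer to \eqref{NS}. The pressure is prescribed in them, whereas in \eqref{NS} it depends on a wake of unknown shape. Moreover, the justifications of steady Prandtl expansions in \cite{GVM,GI} construct particular solutions near forward-moving layers, and give no information on arbitrary solutions.

\medskip
\noindent{\bf Reversal in the Stokes and Navier--Stokes equations.}
Chang, Kang and Min \cite{CKM} proved that Stokes flow in a half-space reverses when a localized inflow is switched off; their paper is the starting point of this one. Separation in that setting was studied further in \cite{CK,KM}, and \cite{CK} also treats the Navier--Stokes equations for small data. Ghil, Ma and Wang \cite{GMW} described separation in plane flows as a structural bifurcation, under conditions on the solution at the wall. The reversal considered here has a different origin. The data are independent of time, and the Stokes flow past the unit sphere has the positive stream function $\frac{r^2}{2}\bigl(1-\frac{3}{2|x|}+\frac1{2|x|^3}\bigr)$. The reversal is therefore an effect of inertia. We are not aware of an earlier proof that it occurs in the flow past a sphere.

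\medskip
\noindent{\bf The mechanism.}
Suppose that the stream function $\psi$ is nonnegative. Then the vorticity has one sign, and we reach a contradiction in three steps.

First, the pressure must drop along the wall. The wall then emits vorticity, and energy is dissipated at a rate of order $\sqrt\nu$ on the streamlines $\psi\approx\sqrt\nu$.

Second, the resulting loss of head has to be carried away. The fluid near the rear pole is too slow to carry it. Hence a layer of strong vorticity leaves the wall before the pole and extends downstream, with a pocket of fluid beneath it.

Third, a minimum principle shows that $\psi\ll\nu^{3/4}$ wherever the vorticity in the pocket is weak. A free shear layer entrains more fluid than such a pocket can supply.

The main difficulty is that the pocket is open at its downstream end, and nothing is known about the wake at distances that grow with the Reynolds number. Since the equations are elliptic, the wake could influence the pocket. We control this influence by proving that no streamline can run backward, even approximately, over a long distance. This yields a function that increases along the flow and serves as a time variable.

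Several of the tools are classical. The lifting to $\R^5$ comes from the theory of vortex rings \cite{Ni,AF}. The maximum principle for the head is used as in \cite{GW}. The function $\gamma$ of Lemma \ref{amick} is an axisymmetric analogue of the one introduced by Amick \cite{Amick} for plane flows. The time variable is a Freidlin--Wentzell quasipotential \cite{FW}, which we use as an exponential weight in the manner of Agmon \cite{Agmon}.

\subsection{Main results}
Let $D$ be the section of $\cE$ by the half-plane $\{(z,r):r>0\}$. Its boundary consists of two rays on the axis and an arc $\Sigma$, the \emph{wall}. The wall is oriented from the front pole $x_-$ to the rear pole $x_+$, and it meets the axis at right angles. The stream function is defined by
\[
u_z=\frac{\partial_r\psi}{r},\qquad u_r=-\frac{\partial_z\psi}{r},\qquad \psi=0\ \text{ on }\partial D .
\]
Since $u\to\mathbf e_z$, we have $\psi/r^2\to\frac12$ at infinity.

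\begin{definition}
An axisymmetric solution {\bf contains a standing vortex ring} if the bounded open set $\{\psi<0\}\subset D$ is not empty.
\end{definition}

No fluid enters or leaves this set, because $\psi$ is constant along streamlines.

\begin{theorem}[\bf Existence of a standing vortex ring]\label{main}
There exists $\nu_*>0$, depending only on $\cB$, such that for $0<\nu<\nu_*$ every axisymmetric solution of \eqref{NS} contains a standing vortex ring.
\end{theorem}

\begin{cor}[\bf Flow reversal]\label{cor}
Let $0<\nu<\nu_*$. For every axisymmetric solution of \eqref{NS} the following hold.
\begin{itemize}
\item[(i)] $u_z<0$ on a nonempty open subset of $\cE$.
\item[(ii)] $u$ vanishes on a circle of positive radius in $\cE$.
\item[(iii)] The closed streamlines fill a set of positive volume.
\end{itemize}
\end{cor}

\begin{remark}
\begin{itemize}
\item[(i)] The theorem concerns all axisymmetric solutions, whether or not they are stable or connected to the Stokes flow. The body need not be convex. Its smoothness at the rear pole is used in an essential way in Proposition \ref{layer}.
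\item[(ii)] We do not obtain a realistic value of $\nu_*$, nor the size or position of the ring. In particular, we do not prove that the ring touches the wall, as it does in experiments.
\end{itemize}
\end{remark}

The paper is organized as follows. Section \ref{prelim} collects identities and basic estimates. Section \ref{drop} treats the pressure drop and the dissipation. Section \ref{far} constructs the time variable. Section \ref{proof} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}. Three auxiliary lemmas are proved in the Appendix.

\section{Preliminaries}\label{prelim}

Throughout, $\nu$ is small and $\ell:=\ln(1/\nu)$. The constants $c,C$ and those implicit in $\lesssim$ depend only on $\cB$.

We regard a function of $x=(z,r)$ as a function on the half-plane, on $\R\times\R^2$ or on $\R\times\R^4$, as convenient. Accordingly $B_R(x)$ denotes a disc or a ball, and $B_R:=B_R(0)$. We write $dA=dz\,dr$, $dV=r\,dA$ and
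\[
\Delta_3=\partial_z^2+\partial_r^2+\tfrac1r\partial_r,\qquad
\Delta_5=\partial_z^2+\partial_r^2+\tfrac3r\partial_r,\qquad
Eg=r\dv\Bigl(\frac{\nabla g}{r}\Bigr)=r^2\Delta_5\Bigl(\frac g{r^2}\Bigr),
\]
where $\dv$ is the divergence in the $(z,r)$-plane.

We use the following known properties of solutions of \eqref{NS} with $\nabla u\in L^2$, for fixed $\nu$ (see \cite{Babenko} and \cite[Chapter X]{Galdi}). They are smooth up to the boundary, $p$ has a limit at infinity, $|\nabla u|=O(|x|^{-3/2})$, and $\nu\int_\cE|\nabla u|^2$ equals the drag on $\cB$. Set
\[
\omega:=\partial_ru_z-\partial_zu_r,\qquad \Om:=\frac\omega r,\qquad \varphi:=\frac\psi{r^2},\qquad \Psi:=\psi+2\nu z,\qquad H:=p+\tfrac12|u|^2,
\]
and normalize $p$ so that $H\to0$ at infinity. These functions, apart from $\omega$, are smooth up to the boundary in the five-dimensional exterior domain. Interior estimates for the vorticity equation give $\Om=O(|x|^{-3/2})$. Since $\psi\Om=\varphi r\omega$, it follows that $\Psi\Om\to0$ at infinity.

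In the components $(z,r)$, the definitions and \eqref{NS} give
\begin{gather}
u=(2\varphi+r\partial_r\varphi,\,-r\partial_z\varphi),\qquad E\psi=r^2\Om,\qquad \Delta_5\varphi=\Om,\label{kin}\\
\nabla H=\Om\nabla\psi+\nu\Delta u=\Om\nabla\Psi+\nu r(\partial_r\Om,-\partial_z\Om).\label{dH}
\end{gather}
Define
\[
b:=\frac1r(\partial_r\Psi,-\partial_z\Psi)=u-\frac{2\nu}r\mathbf e_r,\qquad
\cL:=u\cdot\nabla-\nu\Delta_5=b\cdot\nabla-\nu\Delta_3 .
\]
Taking the curl of \eqref{dH}, and using $\Delta_5\psi=r^2\Om+4u_z$, we find
\begin{equation}\label{L}
\cL\Om=0,\qquad \cL(\psi+4\nu z)=-\nu r^2\Om .
\end{equation}
Since $\dv(rb)=0$, the formal adjoint of $-\cL$ with respect to $dV$ is
\[
\cM:=b\cdot\nabla+\nu\Delta_3=u\cdot\nabla+\nu E .
\]
Let $g$ have bounded support, with $g/r^2$ smooth and $\partial_ng=0$ on $\Sigma$. By \eqref{dH},
\[
\partial_zg\,\partial_rH-\partial_rg\,\partial_zH=r\Om\,u\cdot\nabla g-\frac\nu r\nabla g\cdot\nabla(r^2\Om),
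\]
and Green's formula yields
\begin{equation}\label{weak}
\int_D\Om\,\cM g\,dV=\int_\Sigma g\,dp .
\end{equation}
We shall take $g=f(\psi)\chi$ with a cutoff function $\chi$. Then
\begin{equation}\label{Mg}
\cM(f(\psi)\chi)=f\,u\cdot\nabla\chi+\nu\chi\bigl(f'r^2\Om+f''|\nabla\psi|^2\bigr)+2\nu f'\nabla\psi\cdot\nabla\chi+\nu fE\chi .
\end{equation}

The proof of Theorem \ref{main} is by contradiction. \emph{Until it is complete, we assume that}
\begin{equation}\label{hyp}
\psi\geq0\quad\text{in }D .
\end{equation}
Since $\varphi$ and $\nabla\varphi$ vanish on the wall, \eqref{hyp} gives $\Om=\partial_n^2\varphi\geq0$ there. By \eqref{L} and the maximum principle in $\R^5$, $\Om\geq0$ everywhere. Extend $u$, $\psi$, $\varphi$ and $\Om$ by zero into the body. Then $\varphi$ is a nonconstant subharmonic function of class $C^{1,1}_{\rm loc}(\R^5)$ with limit $\frac12$ at infinity. Hence $\Om\not\equiv0$, and so $\Om>0$ in $D$. Comparing $\varphi$ with the harmonic function that has the same boundary values, we get
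\begin{equation}\label{phi}
0\leq\varphi\leq\tfrac12,\qquad \varphi\lesssim\dist(\cdot,\cB).
\end{equation}
On the axis \eqref{dH} reads $\partial_zH=2\nu\Om\geq0$. Therefore
\begin{equation}\label{poles}
p(x_-)\geq0\geq p(x_+).
\end{equation}

\subsection{Integral and pointwise estimates}
The next two lemmas follow from \eqref{phi} and local regularity theory. Their proofs are given in Appendices \ref{A1} and \ref{A2}.

\begin{lemma}\label{basic}
We have $\nu\norm{\nabla u}_{L^2(\cE)}^2\lesssim1$ and $|u|+|\Om|+|\nabla\Om|\leq\nu^{-C}$ in $D$. Let $x_0$ lie on the axis, let $\nu\leq R\leq\nu^{-1}$ and $L>0$, and put $\alpha:=\sup_{B_{2R}(x_0)}\varphi$. Then
\begin{equation}\label{mass}
\int_{B_R(x_0)}\Om\,dV\lesssim\ell R(\alpha+\nu),\qquad
\int_{B_R(x_0)\cap\{\psi<L\}}|u|^2\,dV\lesssim LR\alpha .
\end{equation}
\end{lemma}

\begin{lemma}\label{wall}
On $\Sigma$ we have $\Om\lesssim\nu^{-1}$ and $|p|\lesssim\ell$. Within distance $\nu/2$ of $\Sigma$ we have $|\nabla\omega|\lesssim\nu^{-2}$. For $\nu\leq s\leq1$, the oscillation of $p$ on $\Sigma\cap B_s(x_\pm)$ is at most $Cs\ell$.
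\end{lemma}

The following bound shows that strong vorticity occurs only where $\psi$ is small.

\begin{lemma}\label{amick}
In $D$ we have $\psi\Om\lesssim\ell+|z|$.
\end{lemma}

\begin{proof}
Let $\gamma:=H-\Psi\Om$. By \eqref{dH}, $\nabla\gamma=-\Psi\nabla\Om+\nu r(\partial_r\Om,-\partial_z\Om)$. Hence, by \eqref{L},
\[
|\nabla\gamma|^2=(\Psi^2+\nu^2r^2)|\nabla\Om|^2,\qquad
\Delta_5\gamma=-\nabla\Psi\cdot\nabla\Om-\nu^{-1}\Psi\,u\cdot\nabla\Om-4\nu\,\partial_z\Om .
\]
The factor $\Psi^2+\nu^2r^2$ is positive in the fluid, including on the axis, because the origin lies inside the body. Thus $|\Delta_5\gamma|$ is locally bounded by a multiple of $|\nabla\gamma|$, and $\gamma$ obeys the minimum principle. It tends to zero at infinity, and $\gamma\geq-C\ell$ on the wall by Lemma \ref{wall}. So $\gamma\geq-C\ell$ everywhere.

Since $\nu\Delta_3H-u\cdot\nabla H=\nu\omega^2\geq0$, the maximum principle gives $H\leq C\ell$. It also gives $\Om\lesssim\nu^{-1}$. The claim follows from $\psi\Om=H-\gamma-2\nu z\Om$.
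\end{proof}

\section{The pressure drop along the wall and the dissipation near the body}\label{drop}

The main result of this section is Proposition \ref{diss}. It gives a lower bound for the dissipation, and it shows that the fluid around the body is not almost at rest. Put
\[
a:=\sup_{B_6}\varphi,\qquad \cD(L):=\nu\int_{B_2\cap\{\psi<L\}}\omega^2\,dV .
\]

\begin{lemma}\label{upper}
For $\sqrt\nu\leq L\leq1$ we have $\cD(L)\lesssim\ell^2L(a+\nu)+\sqrt{\nu L}$. In particular, $\cD(\sqrt\nu)\lesssim\ell^2\sqrt\nu$.
\end{lemma}

\begin{proof}
Let $\chi$ be a radial cutoff function equal to $1$ on $B_2$ and supported in $B_3$. Let $f(s)=s$ for $s\leq L$ and $f(s)=0$ for $s\geq2L$, with $0\leq f(s)\leq s$, $|f'|\lesssim1$ and $|f''|\lesssim L^{-1}$. For $g=f(\psi)\chi$ the right-hand side of \eqref{weak} vanishes. By \eqref{Mg}, with all integrals taken over $B_3$ with respect to $dV$,
\[
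\cD(L)\lesssim\int\Om f|u|+\nu\int_{L\leq\psi<2L}\Om\Bigl(\Om+\frac{|u|^2}L\Bigr)+\nu\int_{\psi<2L}\omega|u|+\nu L\int\Om .
\]
Lemma \ref{amick} gives $\Om^2f^2\lesssim\ell L\Om$. By the Cauchy--Schwarz inequality and \eqref{mass}, the first term is $\lesssim\ell L(a+\nu)$. In the second term $\Om\lesssim\ell/L$, so it is $\lesssim\ell^2\nu L^{-1}(a+\nu)$. The third is $\lesssim\sqrt{\nu L}$, because $\nu\norm\omega_{L^2}^2\lesssim1$. The last is $\lesssim\nu\ell L(a+\nu)$.
\end{proof}

Let $\Phi:=\frac12(1-z/|x|)$. Then $0\leq\Phi\leq1$, $\Phi(x_-)=1$ and $\Phi(x_+)=0$.

\begin{lemma}[\bf Pressure drop]\label{pressure}
We have $\int_\Sigma\Phi\,dp\leq-c/\ell$.
\end{lemma}

\begin{proof}
The field $W:=x/|x|^3$ is free of divergence and curl in $\cE$. Multiply \eqref{dH} by $W$, integrate over $\cE\cap B_R$, and let $R\to\infty$. Since $\Delta u=-\curl\curl u$, the viscous term reduces to a boundary term. With $n$ pointing into the fluid, \eqref{kin} gives
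\[
-\int_{\partial\cB}p\,W\cdot n\,dS=c\lim_{R\to\infty}\int_{B_R\subset\R^5}\frac{(2\varphi+x\cdot\nabla\varphi)\Delta_5\varphi}{|x|^3}\,dx+O\Bigl(\nu\int_{\partial\cB}\omega\,dS\Bigr).
\]
Here $\varphi\Delta_5\varphi\geq0$. Let $\varphi'$ be the derivative of $\varphi$ with respect to $|x|$. Integration by parts in $\R^5$ shows that
\[
\lim_{R\to\infty}\int_{B_R}\frac{(x\cdot\nabla\varphi)\Delta_5\varphi}{|x|^3}\,dx=3\int_{\R^5}\frac{(\varphi')^2}{|x|^3}\,dx .
\]
The terms on $\partial B_R$ tend to zero because $r|\nabla\varphi|\to0$ at infinity, by \eqref{kin}.

Let $\bar\varphi(R)$ be the mean of $\varphi$ over $\partial B_R\subset\R^5$. Integrating $ru_z=\partial_r\psi$, we see that $2\bar\varphi(R)$ is the mean of $u_z$ over $B_R\subset\R^3$. Since $\norm{u-\mathbf e_z}_{L^6(\R^3)}\lesssim\nu^{-1/2}$, we get $\bar\varphi(\nu^{-2})\geq\frac14$. Also $\bar\varphi(R_0)=0$ for some $R_0>0$ depending on $\cB$. Therefore
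\[
\int_{\R^5}\frac{(\varphi')^2}{|x|^3}\,dx\gtrsim\int_{R_0}^{\nu^{-2}}\bar\varphi'(R)^2R\,dR\gtrsim\frac1\ell .
\]

By Lemma \ref{wall}, for $x\in\partial\cB$ we have $\omega\geq\frac12\omega(x)$ on the normal segment of length $c\nu^2\omega(x)\leq\nu/2$ issuing from $x$. On this segment $\psi<\sqrt\nu$. Hence
\[
\int_{\partial\cB}(\nu\omega)^3\,dS\lesssim\cD(\sqrt\nu)\lesssim\ell^2\sqrt\nu,
\]
and the viscous term is negligible.

Finally, $d\Phi=-\frac r2W\cdot n\,ds$ along $\Sigma$. We have thus shown that $\int_\Sigma p\,d\Phi\geq c/\ell$. Since $\int_\Sigma\Phi\,dp=-p(x_-)-\int_\Sigma p\,d\Phi$, the lemma follows from \eqref{poles}.
\end{proof}

For later use, we state the lower bound for certain minorants of $\Om$ as well.

\begin{proposition}[\bf Lower bound for the dissipation]\label{diss}
There exist a constant $K$ and a smooth function $g_*\geq0$, supported in $P:=\overline D\cap B_2\cap\{r\geq c\ell^{-3}\}$, with the following property. Let $L_\pm:=\ell^{\pm K}\sqrt\nu$. If $0\leq\tOm\leq\Om$ on $P$ and $\int(\Om-\tOm)\cM g_*\,dV\geq0$, then
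\begin{equation}\label{lower}
\widetilde\cD:=\nu\int_{P\cap\{L_-<\psi<L_+\}}r^2\,\tOm\,\Om\,dV\geq\ell^{-C}\sqrt\nu .
\end{equation}
Moreover, $a\geq\ell^{-C}$.
\end{proposition}

\begin{proof}
Cut off $\Phi|_\Sigma$ within distance $\ell^{-3}$ of the poles. By Lemma \ref{wall} and integration by parts, this changes $\int_\Sigma\Phi\,dp$ by $O(\ell^{-2})$. Extend the resulting function constantly along the normals, and cut it off at distance $c\ell^{-3}$ from the wall. We obtain $\chi\geq0$, supported in $P$, such that
\[
\partial_n\chi=0\ \text{on }\Sigma,\qquad \norm\chi_{C^2}\leq\ell^C,\qquad \int_\Sigma\chi\,dp\leq-c/\ell .
\]
Let $F$ be a cutoff function at scale $L_+$, equal to $1$ on $[0,L_+/2]$ and to $0$ on $[L_+,\infty)$. Put $g_*:=F(\psi)\chi$. By \eqref{weak} and the hypothesis, $\int\tOm\,\cM g_*\,dV\leq-c/\ell$.

We estimate this integral using \eqref{Mg}, Lemma \ref{basic} and $\tOm^2\leq\tOm\Om\leq\Om^2$. We split the convective term at $\psi=L_-$, and we apply Lemma \ref{amick} to the term containing $F''$. This gives, with $C_1$ independent of $K$,
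\[
\frac c\ell\leq\ell^{C_1}\biggl[\Bigl(\frac{\widetilde\cD L_+}\nu\Bigr)^{\frac12}+\Bigl(\frac{\cD(\sqrt\nu)L_-}\nu\Bigr)^{\frac12}+\frac{\widetilde\cD}{L_+}+\frac\nu{L_+^2}+\Bigl(\frac\nu{L_+}\Bigr)^{\frac12}+\nu\biggr].
\]
The second and fourth terms in the bracket are $\lesssim\ell^{1-K/2}$, and the last two are at most $\nu^{1/4}$. Taking $K=2C_1+6$, we obtain \eqref{lower}.

For $\tOm=\Om$, \eqref{lower} gives $\cD(L_+)\geq\ell^{-C}\sqrt\nu$. Lemma \ref{upper} then gives the bound for $a$.
\end{proof}

\section{Direction of the flow far from the body}\label{far}

In this section we find a long range of distances over which the streamlines with small $\psi$ stay near the axis and cannot run backward. The main result is Proposition \ref{action}.

\subsection{Confinement near the axis}
Let $J:=\lceil\ell^{0.95}\rceil$ and $\varepsilon:=\ell^{-1/10}$.

\begin{lemma}\label{funnel}
There exist an integer $j_0$ with $10\leq j_0\leq\ell^{0.96}$ and a family of at most $\ell^{0.6}$ dyadic intervals, called exceptional, such that the following holds for $X_0:=2^{j_0}$ and $X:=2^JX_0$. Let $\sigma$ be a path in $\{\psi\leq\nu^{1/3}\}\cap B_{4X}$ that meets $B_{20}$, and let $x=(z,r)\in\sigma$ with $|x|\geq X_0$. Then $r\leq|z|/5$. Moreover, $r\leq\varepsilon|z|$ unless $|z|$ lies in an exceptional interval.
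\end{lemma}

\begin{proof}
Let $m(R)$ be the mean of $\varphi^2$ over $\partial B_R\subset\R^5$. Since $\Delta_5\varphi^2\geq2|\nabla\varphi|^2$, the function $m$ is nondecreasing and
\[
R^{-3}\int_{B_R}|\nabla\varphi|^2\,dx\lesssim m(2R)-m(R).
\]
We have $m\leq\frac14$ and $m(12)\gtrsim a^2\geq\ell^{-C}$. Hence the numbers $\delta_j:=\ln\bigl(m(2^{j+3})/m(2^{j+2})\bigr)\geq0$ satisfy
\begin{equation}\label{sum}
\sum_{j\geq10}\delta_j\lesssim\ln\ell .
\end{equation}
Suppose that $\delta_j$ is smaller than a suitable absolute constant, and put $R:=2^{j+2}$ and $\mu:=\bar\varphi(R)$. The Poincar\'e and trace inequalities give $\mu^2\geq\frac12m(R)\geq\ell^{-C}$ and
\begin{equation}\label{flat}
\int_{B_R\subset\R^5}\bigl(R^2|\nabla\varphi|^2+|\varphi-\mu|^2\bigr)dx\lesssim\delta_j\mu^2R^5 .
\end{equation}

Let $x\in\sigma$ satisfy $2^j\leq|x|<2^{j+1}$ and $r=r(x)\geq\nu^{1/10}$. Every circle centered at $x$ with radius less than $r/2$ meets $\sigma$, and at the intersection $\varphi\leq4\nu^{1/3}r^{-2}\leq\mu/2$. The one-dimensional Sobolev inequality on these circles and \eqref{flat} give
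\[
\mu^2\lesssim\int_{B_{r/2}(x)}\bigl(|\nabla\varphi|^2+r^{-2}|\varphi-\mu|^2\bigr)dA\lesssim\delta_j\mu^2(R/r)^5 .
\]
Thus every $x\in\sigma$ with $2^j\leq|x|<2^{j+1}$ satisfies $r/|x|\lesssim\delta_j^{1/5}+\nu^{1/10}$.

By \eqref{sum}, only $O(\ln\ell)$ of the $\delta_j$ exceed a given small constant. So there are $J+3$ consecutive indices $j_0,j_0+1,\dots$ in $[10,\ell^{0.96}]$ for which none does. Also, only $O(\ell^{1/2}\ln\ell)$ of the $\delta_j$ exceed $c\varepsilon^5$. We declare the corresponding intervals $[2^j,2^{j+1}]$ and their neighbors to be exceptional.
\end{proof}

We fix $X_0$ and $X$, and put $Y:=\sqrt{X_0X}$. Note that $X$ exceeds every fixed power of $\ell$, while $X=\nu^{-o(1)}$ as $\nu\to0$. We write $A\lessapprox B$ if $A\leq X^CB$. Let $\cK$ be the set of points with $X_0\leq|z|\leq X$ that satisfy the two conclusions of Lemma \ref{funnel}.

A \emph{slab} is a component of $\{Z_1\leq|z|\leq Z_2\}$, where $X_0\leq Z_1<Z_2\leq X$. The following estimate of Phragm\'en--Lindel\"of type is proved in Appendix \ref{A3}.

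\begin{lemma}\label{PL}
Fix $\kappa>0$. Let $v$ be continuous in a slab, subharmonic in its interior in $\R^5$, and zero outside $\cK$, with $0\leq v\leq1$. If $\nu$ is small, then $v\leq\nu^{10}$ wherever $2^{\kappa J}Z_1\leq|z|\leq2^{-\kappa J}Z_2$.
\end{lemma}

\subsection{A time variable}
Set
\[
\lambda:=\nu^{4/5},\qquad T_0:=\nu^{9/10},\qquad S:=\{x\in D\cap B_{4X}:\lambda<\psi<\nu^{1/3}\}.
\]
For an oriented polygonal path $\sigma$ in $S$ with unit tangent $\tau$, define the \emph{action}
\[
\mathcal A(\sigma):=\frac12\int_\sigma\bigl(|b|+b\cdot\tau\bigr)\,ds\geq0 .
\]
It is small only if the fluid along $\sigma$ moves essentially against the direction of $\sigma$, or hardly moves at all.

\begin{proposition}\label{action}
Let $\sigma\subset S$ lead from $B_{20}$ to $\{z\geq Y\}$, or from $\{z<0,\ |x|\geq X\}$ to $B_{20}$. Then $\mathcal A(\sigma)\geq T_0$.
\end{proposition}

\begin{proof}
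Suppose that $\mathcal A(\sigma)<T_0$. Erasing loops and passing to subarcs do not increase the action. By Lemma \ref{funnel} we may therefore assume that $\sigma$ is a simple arc in $\cK$ that crosses a slab in the direction of increasing $z$, and meets its faces only at the endpoints. Initially $Z_1=X_0$ and $Z_2=Y=2^{J/2}Z_1$.

Let $\cV$ be the part of the slab between $\sigma$ and the axis. Every point of $\cV$ lies vertically below a point of $\sigma$, so $\cV\subset\cK$. Put
\[
q:=\Psi-\lambda/2,\qquad M:=\max_\sigma q .
\]
Then $Eq\geq0$, $q\leq\psi\leq r^2/2$, and $q<0$ near the axis. On $\sigma$ we have $\lambda/3\leq q\leq\nu^{1/3}$.

Let $\eta=\eta(z)$ be a cutoff function supported in the middle half of the slab, where fractions of a slab are measured in the variable $\ln|z|$. Lemma \ref{PL}, applied to $r^{-2}(q-M)_+\mathbf 1_\cV$, shows that
\begin{equation}\label{2M}
q\leq2M\quad\text{in the part of $\cV$ lying in the middle half.}
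\end{equation}
Multiply $\dv(\nabla q/r)\geq0$ by $\eta^2q_+$ and integrate over $\cV$. On $\sigma$ the outward normal derivative satisfies
\[
r^{-1}\partial_nq=b\cdot\tau=(|b|+b\cdot\tau)-|b|.
\]
Hence
\begin{equation}\label{cacc}
\frac12\int_\cV\eta^2\frac{|\nabla q_+|^2}r\,dA+\int_\sigma\eta^2q|b|\,ds\leq2MT_0+2\int_\cV(\eta')^2\frac{q_+^2}r\,dA .
\end{equation}

{\it \underline{1. Reduction to an arc on which $q\geq M/2$}.}\quad
Take $\eta=1$ on the middle third of the slab, and let $\sigma'$ be a subarc that crosses the middle third in the direction of increasing $z$. Since $q_+\leq\min\{2M,r^2\}$ and $T_0\leq M$, \eqref{cacc} gives $\int_{\sigma'}q|b|\,ds\lessapprox M^2$. Along $\sigma'$,
\[
|\partial_sq|^2=r^2\bigl(|b|^2-(b\cdot\tau)^2\bigr)\leq2r^2|b|\,(|b|+b\cdot\tau).
\]
By the Cauchy--Schwarz inequality, the oscillation of $q^{3/2}$ on $\sigma'$ is $\lessapprox M\sqrt{T_0}$.

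Let $M':=\max_{\sigma'}q$. Either $q\geq M'/2$ on $\sigma'$, or
\[
M'\lessapprox M(T_0/M)^{1/3}\lesssim\nu^{1/30}M,\qquad\text{and so}\qquad M'\leq\nu^{1/40}M .
\]
In the second case we repeat the argument with $\sigma'$ and its slab. This case cannot occur twenty times in succession, because $\nu^{1/3+1/2}<\lambda/3$. We may thus assume that $M/2\leq q\leq M$ on $\sigma$, and that $Z_2/Z_1\geq2^{cJ}$.

{\it \underline{2. The contradiction}.}\quad
Choose a dyadic interval $[Z,2Z]$ of values of $|z|$ that lies in the middle half and is not exceptional. For such $z$, let $h(z)\leq2\varepsilon Z$ be the height of the lowest point of $\sigma$ above $(z,0)$, and put
\[
e(z):=\int_0^{h(z)}(\partial_rq_+)^2\,\frac{dr}r .
\]
Then $q_+\leq r\sqrt e$ for $r\leq h$. In particular $M/2\leq h\sqrt e$, and so $e\gtrsim M^2/(\varepsilon Z)^2$. By \eqref{2M}, the bound $q_+\lesssim r\sqrt e$ also holds at the points of $\cV$ with $r>h$. Therefore $q_+^2/r\lesssim M\sqrt e$ on the whole vertical section of $\cV$.

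Now let $\eta$ be a bump function on this dyadic interval with $(\eta')^2\lesssim Z^{-2}\eta$, and let $I:=\int\eta^2e\,dz$. By \eqref{cacc},
\[
I\lesssim MT_0+\frac{M\varepsilon}Z\int\eta\sqrt e\,dz\lesssim MT_0+M\varepsilon Z^{-1/2}\sqrt I .
\]
Since $T_0Z\leq M$, it follows that $I\lesssim M^2/Z$. But the lower bound for $e$ gives $I\gtrsim\varepsilon^{-2}M^2/Z$. This is impossible for small $\nu$.
\end{proof}

For a set $G$ and $x\in S$, let $T_G(x)$ be the minimum of $T_0$ and the infimum of the actions of the paths in $S$ from $G\cap S$ to $x$. This function is locally Lipschitz in $S$ and vanishes on $G\cap S$. Extending a path by a short segment, we see that at almost every point $\nabla T_G\cdot\tau\leq\frac12(|b|+b\cdot\tau)$ for all unit vectors $\tau$. This means that $|\nabla T_G-\frac12b|\leq\frac12|b|$, that is,
\begin{equation}\label{HJ}
|\nabla T_G|^2\leq b\cdot\nabla T_G\qquad\text{a.e. in }S .
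\end{equation}

\section{The shear layer behind the body}\label{proof}

Set
\[
L:=X^5\sqrt\nu,\qquad \rho:=X^{-6},\qquad t:=X^{-12}L^{-1}.
\]

\subsection{Detachment of the layer}

\begin{proposition}\label{layer}
There exists a simple arc $\Lambda$ in $B_{3X}\setminus\overline{B_\rho(x_+)}$ on which $\Om>t$, with the following properties. It starts at a point of $\Sigma$ other than the poles, lies in $D$ thereafter, and ends on first reaching the line $z=X/2$.
\end{proposition}

\begin{proof}
Let $G_0:=(\overline D\cap B_{3X})\setminus\overline{B_\rho(x_+)}$. Call a component of $\{\Om>t\}\cap G_0$ \emph{rooted} if it contains a point of $\Sigma$. By Lemma \ref{amick},
\begin{equation}\label{M1}
\psi\leq M_1:=X^{19}\sqrt\nu\qquad\text{on }\{\Om>t\}\cap G_0 .
\end{equation}
If a rooted component contains a point with $|x|\geq X$ and $z\geq0$, then $z>X/2$ at that point by Lemma \ref{funnel}, and $\Lambda$ exists. Suppose that there is no such point.

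{\it \underline{1. Removal of the other components}.}\quad
Let $U$ be the union of the components that are not rooted, and put $\tOm:=\Om-(\Om-t)\mathbf 1_U$ on $G_0$. Then
\begin{equation}\label{small}
\tOm\leq\min\{\Om,t\}\qquad\text{where }|x|\geq X\text{ and }z\geq0 .
\end{equation}
Let $\beta$ be smooth and convex, and zero on a neighborhood of $(-\infty,t]$. Then $\beta(\Om)\mathbf 1_U$ is smooth in $G_0$, vanishes near the wall, and satisfies $\cL(\beta(\Om)\mathbf 1_U)\leq0$. Letting $\beta(s)\to(s-t)_+$, we obtain
\begin{equation}\label{super}
\int(\Om-\tOm)\cM g\,dV\geq0
\end{equation}
for every smooth $g\geq0$ with compact support in $G_0\cap\{r>0\}$. Thus $\tOm$ is a weak supersolution for $\cL$. Taking $g=g_*$, we also see that $\tOm$ satisfies \eqref{lower}.

{\it \underline{2. The test function}.}\quad
Let $\chi$ be a product of radial cutoff functions, equal to $1$ on $B_X\setminus B_{3\rho}(x_+)$ and supported in $B_{2X}\setminus B_{2\rho}(x_+)$. Choose a smooth function $f$ such that
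\begin{itemize}
\item $f$ is supported in $[L_-/2,2L]$, and $0\leq f(s)\leq s$ for $s\geq0$;
\item $f$ is convex on $[0,L]$, and $f'=1$ on $[L_-,L]$;
\item $|f'|\lesssim1$ and $|f''|\lesssim L_-^{-1}$ everywhere, and $|f''|\lesssim L^{-1}$ on $[L,2L]$.
\end{itemize}
Then $g:=f(\psi)\chi$ has compact support in $S$. On this support $\Om\lessapprox\nu^{-1/2}$ by Lemma \ref{amick}. Nonnegative functions satisfy $(f')^2\lesssim\norm{f''}_\infty f$ and $|\nabla\chi|^2\lesssim\norm{\nabla^2\chi}_\infty\chi$. Hence \eqref{Mg} and \eqref{mass} give
\[
\int|\cM g|\,dV\lessapprox1,\qquad\int\Om|\cM g|\,dV\lessapprox\sqrt\nu,\qquad\int\Om\frac{|\nabla g|^2}g\,dV\lessapprox\nu^{-1/2}.
\]
Since $\cL(\Om\ln\Om)=-\nu|\nabla\Om|^2/\Om$ and $|\Om\ln\Om|\lesssim\ell\Om+\nu$, we also have
\[
\int g\frac{|\nabla\Om|^2}\Om\,dV=\frac1\nu\int\Om\ln\Om\;\cM g\,dV\lessapprox\nu^{-1/2}.
\]

To eliminate the upstream side, let $\Theta:=T_G/T_0$ with $G=\{z<0,\ |x|\geq X\}$. Then $0\leq\Theta\leq1$ and $\Theta=0$ on $G\cap S$. By Proposition \ref{action}, $\Theta=1$ on $B_{20}\cap S$. Testing the inequality $\cL\tOm\geq0$ with the Lipschitz function $g\Theta$, we get
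\[
\int\Theta\tOm\,\cM g\,dV+\int g\tOm\,b\cdot\nabla\Theta\,dV+\nu\int(\tOm\nabla g-g\nabla\tOm)\cdot\nabla\Theta\,dV\leq0 .
\]
By \eqref{HJ}, $b\cdot\nabla\Theta\geq T_0|\nabla\Theta|^2$. Young's inequality therefore yields
\begin{equation}\label{balance}
\int\Theta\tOm\,\cM g\,dV\leq\frac{\nu^2}{T_0}\int\Bigl(\Om\frac{|\nabla g|^2}g+g\frac{|\nabla\Om|^2}\Om\Bigr)dV\lessapprox\nu^{3/5}.
\end{equation}

{\it \underline{3. The balance}.}\quad
Expand the left-hand side of \eqref{balance} by \eqref{Mg}. On $\{\psi\leq L\}$ we have $f'\geq0$ and $f''\geq0$. On $P\cap\{L_-<\psi<L_+\}$ we have $\Theta=\chi=f'=1$. By \eqref{lower}, the term $\nu\chi(f'r^2\Om+f''|\nabla\psi|^2)$ thus contributes at least $\ell^{-C}\sqrt\nu$ on $\{\psi\leq L\}$.

We bound all other contributions by \eqref{mass} and Lemma \ref{amick}.
\begin{itemize}
\item[(a)] On $\{L<\psi<2L\}$ we have $\Om\lesssim X/L$. There the same term contributes $O(\ell\nu X^4/L)$.
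\item[(b)] Near the rear pole $\varphi\lesssim\rho$ by \eqref{phi}, and $\Om^2f^2\lesssim\ell L\Om$. So the convective term on $B_{3\rho}(x_+)$ is
\[
\lesssim\rho^{-1}(\ell^2L\rho^2)^{1/2}(L\rho^2)^{1/2}=\ell L\rho .
\]
\item[(c)] On $B_{2X}\setminus B_X$ we have $\Theta\tOm\leq\sqrt{t\Om}$ by \eqref{small}. So the convective term there is
\[
\lesssim X^{-1}L(t\ell X)^{1/2}(LX)^{1/2}=L(\ell tL)^{1/2}.
\]
\item[(d)] The last two terms of \eqref{Mg} contribute $\lessapprox\sqrt{\nu L}+\nu L\lessapprox\nu^{3/4}$.
\end{itemize}
Each of these is $O(\ell\sqrt\nu/X)$. Since $X$ exceeds every power of $\ell$, the left-hand side of \eqref{balance} is at least $\frac12\ell^{-C}\sqrt\nu$. This contradicts \eqref{balance}.
\end{proof}

\subsection{The fluid beneath the layer}
Let $\cW\subset D$ be the Jordan domain bounded by $\Lambda$, a segment of the line $z=X/2$, the axis between $x_+$ and that line, and the part of $\Sigma$ between the initial point of $\Lambda$ and $x_+$. Since $\Lambda$ avoids $B_\rho(x_+)$,
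\begin{equation}\label{pocket}
D\cap B_\rho(x_+)\subset\cW .
\end{equation}
Put $k:=t/(2M_1)=\frac12X^{-36}\nu^{-1}$.

\begin{proposition}\label{minimum}
In $\cW\cap B_{15}$ we have $\Om\geq k(\psi-3\lambda)$.
\end{proposition}

\begin{proof}
By \eqref{M1}, the function $v:=r^{-2}(\psi-M_1)_+\mathbf 1_\cW$ is subharmonic in $\{z<X/2\}\subset\R^5$, and it has bounded support. For $z\geq X_0$ it vanishes outside $\cK$, by Lemma \ref{funnel} applied to $\Lambda$. Lemma \ref{PL} gives $v\leq\nu^{10}$ at $z=2Y$. The maximum principle extends this bound to $z\leq2Y$. Hence $\psi\leq2M_1$ in $\cW\cap\{z\leq2Y\}$.

For $z\leq2Y$ define
\[
w:=\bigl(k(\psi+4\nu z-2\lambda)-\Om\bigr)_+\mathbf 1_\cW .
\]
This function vanishes near the wall and the axis. It also vanishes near $\Lambda$, since $kM_1<t$. Its support lies in $S$, and $|w|+|\nabla w|\leq\nu^{-C}$. By \eqref{L}, $\cL w\leq0$ weakly.

Let $T:=T_{B_{20}}$, so that $T=T_0$ for $z\geq Y$ by Proposition \ref{action}. Let $\eta(z)$ be a cutoff function equal to $1$ for $z\leq Y$ and to $0$ for $z\geq2Y$. Test $\cL w\leq0$ with $w\eta^2e^{-T/\nu}$. All terms containing $\eta'$ carry the factor $e^{-T_0/\nu}$, and so
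\[
\int\eta^2e^{-T/\nu}\Bigl(\nu|\nabla w|^2-w\nabla w\cdot\nabla T+\frac{w^2}{2\nu}\,b\cdot\nabla T\Bigr)dV\leq\nu^{-C}e^{-T_0/\nu}.
\]
By \eqref{HJ}, the expression in parentheses is at least $\frac\nu2|\nabla w|^2$. Since $T=0$ on $B_{20}\cap S$,
\[
\int_{B_{20}}|\nabla w|^2\,dV\leq\nu^{-C}\exp(-\nu^{-1/10}).
\]
As $w=0$ on $\cB$, the Poincar\'e inequality and the Lipschitz bound give $w\leq1$ in $B_{15}$. The claim follows, because $k\lambda\to\infty$ and $\nu/\lambda\to0$.
\end{proof}

\subsection{Entrainment}
We now prove the main results.

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{hyp}, with $\nu$ small. In $D\cap B_{15}$ define
\[
y:=\Bigl(1-\frac\Om{k\lambda}\Bigr)_+\mathbf 1_\cW .
\]
Since $k\lambda<t$, this function vanishes near $\Lambda$. It is therefore locally Lipschitz, with $0\leq y\leq1$ and $\cL y\leq0$. By Proposition \ref{minimum},
\begin{equation}\label{slow}
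\psi\leq4\lambda\quad\text{and}\quad|\Psi|\leq5\lambda\qquad\text{where }y>0 .
\end{equation}
Let $Q$ be the set of points of $D\cap B_{13}$ at distance greater than $\rho/20$ from $\partial D$. These are uniformly Lipschitz domains as $\rho\to0$, so they satisfy the $L^1$ Poincar\'e inequality with a uniform constant.

{\it \underline{1. A transition occurs in $Q$}.}\quad
By \eqref{pocket}, the disc of radius $\rho/10$ centered at $x_++\frac\rho2(1,1)$ lies in $Q\cap\cW$. The mean of $\Om$ over this disc is $O(\rho^{-1})$, by \eqref{phi} and \eqref{local} below. This is much smaller than $k\lambda$. Hence $y\geq\frac12$ on a subset of $Q$ of area $\gtrsim\rho^2$.

On the other hand, the mean of $\varphi^2$ over $B_{12}\subset\R^5$ is $\gtrsim a^2$. So $\varphi\gtrsim a$ and $r\gtrsim a^2$ on a subset of $B_{12}$ of area $\gtrsim a^2$. Since $a\geq\ell^{-C}$, this set lies in $Q$ by \eqref{phi}, and $y=0$ on it by \eqref{slow}.

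Let $N:=\{x\in Q:\frac14<y<\frac12\}$. The Poincar\'e inequality, applied to $y$ truncated at the levels $\frac14$ and $\frac12$, gives
\begin{equation}\label{iso}
\rho^4\lesssim\Bigl(\int_N|\nabla y|\,dA\Bigr)^2\leq|N|\int_Q|\nabla y|^2\,dA .
\end{equation}

{\it \underline{2. Upper bounds}.}\quad
Let $\zeta$ be a cutoff function equal to $1$ on $Q$, supported in $B_{14}$ at distance at least $\rho/40$ from $\partial D$, with $|\nabla\zeta|\lessapprox1$. On its support $r$ and $r^{-1}$ are $\lessapprox1$. The norms below are those of $L^2(dA)$.

Test $\cL y\leq0$ with $\zeta^2y$. Since $rb=(\partial_r\Psi,-\partial_z\Psi)$, integration by parts and \eqref{slow} give
\[
\Bigl|\int\zeta^2y\,b\cdot\nabla y\,dV\Bigr|\leq2\int|\Psi|\,y\,\zeta|\nabla\zeta||\nabla y|\,dA\lessapprox\lambda\norm{\zeta\nabla y}.
\]
Consequently $\norm{\zeta\nabla y}\lessapprox\lambda/\nu$, and so $\norm{\nabla(\zeta y)}\lessapprox\lambda/\nu$.

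Next test $\dv(\nabla\psi/r)=r\Om$ with $\zeta^2y^2\psi$. Since $\psi\Om\geq0$, \eqref{slow} gives $\norm{\zeta y\nabla\psi}\lessapprox\lambda\norm{\nabla(\zeta y)}$. Testing the same equation with $\zeta^2y^2$, we find
\[
\int\zeta^2y^2\Om\,dA\lessapprox\norm{\zeta y\nabla\psi}\,\norm{\nabla(\zeta y)}\lessapprox\lambda(\lambda/\nu)^2 .
\]
On $N$ we have $y>\frac14$ and $\Om>k\lambda/2$. Hence $|N|\lessapprox k^{-1}(\lambda/\nu)^2$.

Inserting both bounds into \eqref{iso}, we obtain
\[
1\lessapprox k^{-1}(\lambda/\nu)^4\lessapprox\nu\cdot\nu^{-4/5}=\nu^{1/5}.
\]
Since $X=\nu^{-o(1)}$, this is false for small $\nu$. All the smallness conditions imposed on $\nu$ depend only on $\cB$. Thus \eqref{hyp} fails for every solution once $\nu<\nu_*(\cB)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, $\psi$ attains a negative minimum at a point $x_*\in D$. There $u=0$, which gives (ii). On the vertical segment from $x_*$ down to the first point of $\partial D$, the derivative $\partial_r\psi=ru_z$ is negative somewhere, which gives (i). By Sard's theorem and compactness, $(\min\psi,0)$ contains an interval of regular values of $\psi$. The corresponding level sets are compact in $D$, so they consist of closed streamlines. This gives (iii).
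\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}

\subsection{Proof of Lemma \ref{basic}}\label{A1}
Test $\Delta_5\varphi=\Om\geq0$ with $\eta^2$ and with $\eta^2\varphi$, where $\eta$ is a cutoff function. For every ball of radius $s$ in $\R^5$ this gives
\begin{equation}\label{local}
\frac1{|B_s|}\int_{B_s(x)}\Om\lesssim s^{-2}\sup_{B_{2s}(x)}\varphi,\qquad
\frac1{|B_s|}\int_{B_s(x)}|\nabla\varphi|^2\lesssim s^{-2}\sup_{B_{2s}(x)}\varphi^2 .
\end{equation}
The same bounds hold for means over discs in the half-plane with $s\leq r(x)/4$.

By \eqref{kin}, $|u|\lesssim\varphi+r|\nabla\varphi|$, and so $\norm u_{L^2(B_3)}\lesssim1$ in $\R^3$. We compute the drag by testing \eqref{NS} with a solenoidal field that is supported in $B_3$ and equals $\mathbf e_z$ near $\cB$. It is $\lesssim\norm u_{L^2(B_3)}^2+\nu\norm u_{L^2(B_3)}\lesssim1$. Hence $\nu\norm{\nabla u}_{L^2}^2\lesssim1$. Sobolev's inequality and finitely many applications of the local Stokes estimates \cite[Chapter IV]{Galdi} on balls of fixed size then give $\norm u_{C^3(\overline\cE)}\leq\nu^{-C}$. This bounds $\Om$ and $\nabla\Om$.

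For dyadic $s\leq R$, cover $B_{3R/2}(x_0)\cap\{s\leq r\leq2s\}$ by $O(R/s)$ discs of radius $s/10$. By \eqref{local}, on this strip
\[
\int\Om\,dV\lesssim R\alpha,\qquad\int|u|\,dA\lesssim Rs\alpha .
\]
There are $O(\ell)$ strips with $s\geq\nu^{C'}$. If $C'$ is large, the remaining ones contribute at most $R\nu$ to $\int\Om\,dV$. This proves the first estimate in \eqref{mass}. Summing over all strips also gives $\int_{B_{3R/2}(x_0)}|u|\,dA\lesssim R^2\alpha$.

Finally, test $\dv(\nabla\psi/r)\geq0$ with $\eta\min\{\psi,L\}$, where $\eta$ equals $1$ on $B_R(x_0)$ and is supported in $B_{3R/2}(x_0)$. We get
\[
\int_{\{\psi<L\}}\eta|u|^2\,dV\leq L\int|\nabla\eta||u|\,dA\lesssim LR\alpha,
\]
which is the second estimate. \qed

\subsection{Proof of Lemma \ref{wall}}\label{A2}
We work in $\R^3$. Let $x\in\partial\cB$. By \eqref{kin}, \eqref{phi} and \eqref{local},
\begin{equation}\label{scales}
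s^{-3}\int_{B_s(x)}|u|^2\lesssim(r(x)+s)^2,\qquad0<s\leq1 .
\end{equation}
The function $v(\xi):=u(x+\nu\xi)$ solves the steady equations with viscosity one in $G_2$, where $G_s:=B_s\cap\nu^{-1}(\cE-x)$. It vanishes on the rescaled wall, which is almost flat. By \eqref{scales}, $\norm v_{L^2(G_2)}\lesssim r(x)+\nu\lesssim1$.

Let $1\leq s<s'\leq2$, and let $\eta$ be a cutoff function between $B_s$ and $B_{s'}$. Test the equations with $\eta^2v-w$, where $w\in H^1_0(G_{s'})$ is Bogovski\u\i's solution of $\nabla\cdot w=v\cdot\nabla\eta^2$. This gives
\[
\norm{\nabla v}_{L^2(G_s)}^2\lesssim(s'-s)^{-1}\bigl(\norm{\nabla v}_{L^2(G_{s'})}\norm v_{L^2(G_{s'})}+\norm v_{L^3(G_{s'})}^3\bigr).
\]
Since $\norm v_{L^3}^3\lesssim\norm v_{L^2}^{3/2}\norm v_{H^1}^{3/2}$, the right-hand side is subquadratic in $\nabla v$. Young's inequality and the usual iteration in $s$ give $\norm v_{H^1(G_1)}\lesssim1$. The local Stokes estimates then bound $v$ in $C^3(G_{3/4})$. Treating $v\cdot\nabla$ as an operator with bounded coefficients and repeating the argument, we get $\norm v_{C^2(G_{1/2})}\lesssim r(x)+\nu$. Thus
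\[
\nu|\omega|+\nu^2|\nabla\omega|+\nu|\nabla p|\lesssim r(x)+\nu\qquad\text{in }\cE\cap B_{\nu/2}(x).
\]
This proves the bound for $\nabla\omega$, and the bound for $\Om(x)$ when $r(x)\geq\nu$. For $r(x)<\nu$, integrate $\nabla\omega$ along the wall from the nearest pole, where $\omega=0$.

For the pressure, let $s_j:=2^j\nu/10$, as long as $s_j\leq c$. Let $\zeta_j$ be a bump function of integral one and radius $s_j/10$, centered at $x+s_jn(x)$. We can write $\zeta_{j+1}-\zeta_j=\nabla\cdot V_j$, where $V_j$ is supported in $\cE\cap B_{4s_j}(x)$ and $|\nabla^iV_j|\lesssim s_j^{-2-i}$ for $i\leq2$. By \eqref{NS} and \eqref{scales},
\[
\Bigl|\int p\,(\zeta_{j+1}-\zeta_j)\Bigr|\leq\int\bigl(|u|^2|\nabla V_j|+\nu|u||\Delta V_j|\bigr)\lesssim r(x)+s_j .
\]
Also $|p(x)-\int p\,\zeta_0|\lesssim r(x)+\nu$.

Given two wall points in $B_s(x_\pm)$, follow both chains up to scale comparable to $s$, which takes $O(\ell)$ steps. Then join the chains by a bounded number of steps of the same kind. The two pressures therefore differ by $O(s\ell)$. The same argument at unit scale shows that the oscillation of $p$ on $\Sigma$ is $O(\ell)$. By \eqref{poles}, $|p|\lesssim\ell$ on $\Sigma$. \qed

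\subsection{Proof of Lemma \ref{PL}}\label{A3}
Let $m(z)$ be the maximum of $v$ on the cross-section at $z$. By the maximum principle, the maximum of $m$ over any interval is attained at an endpoint. Hence, starting from a given $z_*$, the function $m$ is nondecreasing in at least one of the two directions, all the way to the end of the slab. If $z_*$ lies in the stated range, we pass at least $\kappa J/2$ dyadic intervals $[Z,2Z]$ in that direction that are not exceptional.

Over such an interval $v$ is supported in $\{r\leq2\varepsilon Z\}$. This tube occupies at most half of any ball of radius $d:=C\varepsilon Z$. By the mean value inequality, $m$ at least doubles over each step of length $d$ in the interval, apart from the first. There are $\gtrsim\varepsilon^{-1}$ such steps in each interval. Since $m\leq1$,
\[
m(z_*)\leq2^{-c\kappa J/\varepsilon}\leq\exp(-c\kappa\ell^{1.05})\leq\nu^{10}
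\]
for small $\nu$. \qed

\end{document}
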